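\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

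\title{Null-homotopic knots are determined by their complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a nontrivial Dehn surgery on a nontrivial null-homotopic knot in a closed oriented 3-manifold never returns the same oriented manifold. This settles a problem of Boileau, and it implies that null-homotopic knots are determined by their complements. As part of the proof, we extend Kronheimer and Mrowka's theorem on $SU(2)$ representations of small surgeries to null-homotopic knots in rational homology spheres, under a positivity hypothesis which cannot be omitted.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Let $K$ be a null-homologous knot in a closed, connected, oriented 3-manifold $Y$, and let $Y_r(K)$ be the result of surgery on $K$ with slope $r\in\Q$. We say that $K$ is the \emph{unknot} $U$ if it bounds an embedded disk. Every $\frac1n$-surgery on the unknot gives back $Y$. The oriented knot complement conjecture \cite[Problem~1.81(D)]{kirby} predicts that no other null-homologous knot admits an orientation-preserving homeomorphism
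\[ Y_r(K)\cong Y. \]

For $Y=S^3$ this is a theorem of Gordon--Luecke \cite{gl}. It was strengthened by Kronheimer--Mrowka \cite{km-p}, who proved Property P, and by Kronheimer--Mrowka--Ozsv\'ath--Szab\'o \cite{kmos}, who proved that every slope characterizes the unknot. Boileau \cite[Problem~1.80]{kirby} asked whether the analogue of Property P holds for \emph{null-homotopic} knots in other 3-manifolds.

Several cases of Boileau's problem are known. Lackenby \cite{lackenby}, building on Gabai \cite{gabai}, treated manifolds with $b_1(Y)>0$. Among rational homology spheres, Gainullin \cite{gainullin} treated L-spaces, where he needed only that $K$ is null-homologous. Daemi--Lidman \cite{dl} used instanton homology to treat those $Y$ which are $SU(2)$-nondegenerate, meaning that $H^1(Y;\ad\rho)=0$ for every $\rho:\pi_1(Y)\to SU(2)$. This condition fails whenever the character variety has positive dimension, for instance for Seifert fibered homology spheres with four or more singular fibers. More recently, Lee \cite{lee} proved the oriented knot complement conjecture for manifolds with finite fundamental group, and for knots in any rational homology sphere whose homology class is isotropic and nonzero.

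We solve Boileau's problem with no assumption on $Y$:

\begin{theorem} \label{thm:main}
Let $K$ be a null-homotopic knot in a closed, connected, oriented 3-manifold $Y$. If there is an orientation-preserving homeomorphism
\[ Y_r(K)\cong Y \]
for some $r\in\Q$, then $K$ is the unknot.
\end{theorem}

\begin{corollary} \label{cor:complement}
Let $K,K'\subset Y$ be knots whose exteriors are related by an orientation-preserving homeomorphism. If $K$ is null-homotopic, then some orientation-preserving homeomorphism of $Y$ takes $K$ to $K'$.
\end{corollary}

\begin{remark} \label{rem:orientation}
Theorem~\ref{thm:main} is false if orientations are ignored. The sister of the figure eight knot complement is the exterior of a null-homologous, hence null-homotopic, knot in $L(5,1)$ with a surgery of slope $\pm1$ yielding $-L(5,1)$; see \cite{mv}. In particular, a surgery on a nontrivial null-homotopic knot can preserve the fundamental group.
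\end{remark}

This does not happen in aspherical manifolds, where Property P holds in its group-theoretic form:

\begin{corollary} \label{cor:aspherical}
Let $K$ be a nontrivial null-homotopic knot in an aspherical $Y$, and let $r\in\Q$. Then $\pi_1(Y_r(K))\not\cong\pi_1(Y)$. If $Y$ and $Y_r(K)$ are both hyperbolic, then $\vol(Y_r(K))>\vol(Y)$.
\end{corollary}

The new case of Theorem~\ref{thm:main} is that of rational homology spheres. For these we prove a stronger statement, about characterizing slopes:

\begin{theorem} \label{thm:slopes}
Let $K$ be a null-homotopic knot in a rational homology sphere $Y$, and let $r=\frac pq$ with $|p|\leq 2$. If $Y_r(K)\cong Y_r(U)$, then $K$ is the unknot.
\end{theorem}

Here $Y_r(U)$ is $Y\#(S^1\times S^2)$, $Y$, or $Y\#\mathbb{RP}^3$ according as $|p|$ is $0$, $1$, or $2$. The case $p=0$ is due to Hom--Lidman \cite{hl} and Ni \cite{ni}, and it is an input to our proof of the other two. Our argument does not reach slopes with $|p|\geq 3$.

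Our strategy has a parallel in Baldwin and Sivek's work on characterizing slopes for the knot $5_2$ \cite{bs}. In their analysis of positive slopes, they first observe, using a formula of Ni--Wu \cite{nw}, that surgery can shift each Heegaard Floer correction term in only one direction. A homeomorphism between two surgeries permutes the $\mathrm{Spin}^c$ structures in an unknown way, but a permutation cannot conceal a one-sided shift, and so all of the shifts vanish \cite[Proposition~2.9 and Lemma~5.1]{bs}. Once the gradings are fixed in this way, the surgery formula is simple enough to isolate a Floer group that detects the genus of the knot.

Our proof has two analogous steps, in a nonabelian setting. In this analogy, the $\mathrm{Spin}^c$ structures are replaced by $SU(2)$ representations, the correction terms by Atiyah--Patodi--Singer rho invariants, and the mapping cone by the pillowcase. The two steps communicate through a family of symmetric operators
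\[ L_\rho:\su\to\su, \qquad \rho\in\Hom(\pi_1(Y),SU(2)), \]
which record how the lifts of $K$ link one another in the universal cover of $Y$; see Definition~\ref{def:L}. Writing $\mu$ for the meridian of $K$, the first step is the following.

\begin{theorem} \label{thm:rigid}
Let $K\subset Y$ be null-homotopic, and suppose that $Y_r(K)\cong Y_r(U)$ for some $r=\frac pq>0$ with $p\in\{1,2\}$. Then:
\begin{enumerate}
\item every representation $\pi_1(Y_r(K))\to SU(2)$ sends $\mu$ to $\pm1$;
\item the operator $r+L_\rho$ is positive definite for every $\rho:\pi_1(Y)\to SU(2)$.
\end{enumerate}
\end{theorem}

The second step says that these two conclusions are incompatible unless $K$ is trivial.

\begin{theorem} \label{thm:reps}
Let $K$ be a nontrivial null-homotopic knot in a rational homology sphere $Y$, and let $0<r\leq2$ be rational. Suppose that $r+L_\rho$ is positive definite for every $\rho:\pi_1(Y)\to SU(2)$. Then there is an irreducible representation
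\[ \sigma:\pi_1(Y_r(K))\to SU(2) \]
with $\sigma(\mu)\neq\pm1$.
\end{theorem}

When $Y=S^3$ we have $L_\rho=0$, and Theorem~\ref{thm:reps} is the theorem of Kronheimer--Mrowka in \cite{km-su2}. The example in Remark~\ref{rem:orientation} shows that the positivity hypothesis is needed in general.

To prove Theorem~\ref{thm:reps} we use holonomy perturbations as in \cite{km-su2}; that method has since been applied to knots in other manifolds in \cite{lpz,gsz}. The difficulty for general $Y$ is that the representations of $\pi_1(Y)$ all lie over a corner of the pillowcase, which the perturbation has to pass. They may form a singular variety, and representations of the knot group may converge to them from many directions. We show that for a null-homotopic knot, the slope of any such direction is an eigenvalue of some $L_\rho$. Positivity then leaves an empty sector at the corner, in exactly the place where we need one. No Floer complex of $Y$ itself is ever used, and this is why we can dispense with nondegeneracy.

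\subsection{Notation}
The symbol $\cong$ between 3-manifolds denotes an orientation-preserving homeomorphism. We identify $SU(2)$ with the unit quaternions and $\su$ with the imaginary quaternions. For a finitely generated group $H$, we write
\[ R(H)=\Hom(H,SU(2)). \]
This is a compact real algebraic set, and group homomorphisms induce polynomial maps between such sets. Instanton homology is taken with coefficients in $\C$.

\subsection{Organization}
In \S\ref{sec:linking} we define the operators $L_\rho$ and prove two surgery formulas. We use these in \S\ref{sec:gradings} to prove Theorem~\ref{thm:rigid}. In \S\ref{sec:pillowcase} we prove Theorem~\ref{thm:reps} and deduce Theorem~\ref{thm:slopes}. In \S\ref{sec:complement} we recall the argument for $b_1(Y)>0$, and then prove Theorem~\ref{thm:main} and its corollaries.

\section{Surgery on null-homotopic knots} \label{sec:linking}

Throughout this section and the next, $K$ is a null-homotopic knot in an arbitrary closed, connected, oriented 3-manifold $Y$.

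\subsection{Equivariant self-linking}

Let $X$ be the exterior of $K$, and fix a basepoint on $\partial X$. Let $G=\pi_1(X)$, and let $\mu,\lambda\in G$ be the meridian and the Seifert longitude, oriented so that $\lk(\mu,K)=1$. We set
\[ \Gamma=\pi_1(Y)=G/\ncl{\mu}. \]
Since $K$ is null-homotopic, we can write
\begin{equation} \label{eq:lambda}
\lambda=\prod_{j=1}^m g_j\,\mu^{\epsilon_j}g_j^{-1}, \qquad g_j\in G,\quad \epsilon_j=\pm1.
\end{equation}
In $H_1(X;\Z)$ the class of $\lambda$ is zero and that of $\mu$ has infinite order, so $\sum_j\epsilon_j=0$. This has two immediate consequences. First, every $\sigma\in R(G)$ satisfies
\begin{equation} \label{eq:central}
\sigma(\mu)=\pm1 \quad\Longrightarrow\quad \sigma(\lambda)=1.
\end{equation}
Second, for any slope $r=\frac pq$ there is a quotient map
\begin{equation} \label{eq:quotient}
\pi_1(Y_r(K))=G/\ncl{\mu^p\lambda^q}\longrightarrow\Gamma,
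\end{equation}
by which we regard elements of $R(\Gamma)$ as representations of $\pi_1(Y_r(K))$.

\begin{definition} \label{def:L}
Let $\ell=\sum_{g\in\Gamma}\ell_g\, g\in\Z[\Gamma]$ be the image of $\sum_j\epsilon_jg_j\in\Z[G]$. For $\rho\in R(\Gamma)$ we define
\[ L_\rho=\sum_{g\in\Gamma}\ell_g\Ad_{\rho(g)}\in\operatorname{End}(\su). \]
\end{definition}

The operator $L_\rho$ depends continuously on $\rho$. To interpret it, let $\tilde Y$ be the universal cover of $Y$. The preimage of $K$ is a union of closed curves $g\tilde K$, one for each $g\in\Gamma$, where $\tilde K$ is singled out by a lift of the basepoint. Let $\tilde\lambda$ be the corresponding lift of $\lambda$. Since $H_1(\tilde Y;\Z)=0$, any two disjoint closed curves in $\tilde Y$ have a well-defined, symmetric linking number.

\begin{lemma} \label{lem:linking}
We have $\ell_g=\lk(\tilde\lambda,g\tilde K)$ for all $g\in\Gamma$. In particular, $\ell$ does not depend on the expression \eqref{eq:lambda}, and each $L_\rho$ is symmetric.
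\end{lemma}

\begin{proof}
The loop $g_j\mu g_j^{-1}$ lifts to a meridian of $g_j\tilde K$. Thus \eqref{eq:lambda} says that, in the complement of all of the lifts of $K$, the curve $\tilde\lambda$ is homologous to the sum over $g$ of $\ell_g$ meridians of $g\tilde K$. This proves the formula. For $g\neq1$ it gives
\[ \ell_g=\lk(\tilde K,g\tilde K)=\lk(g^{-1}\tilde K,\tilde K)=\ell_{g^{-1}}, \]
and the transpose of $\Ad_{\rho(g)}$ is $\Ad_{\rho(g^{-1})}$.
\end{proof}

\subsection{Two surgery formulas} \label{ssec:formulas}

Given a closed oriented 3-manifold $Z$ and $\rho\in R(\pi_1(Z))$, we set
\[ h(Z,\rho)=\dim_\R H_1(Z;\ad\rho). \]
We write $\eta(Z,\rho)$ for the rho invariant of the rank 3 flat unitary bundle $\ad\rho\otimes\C$. This is an invariant of the oriented manifold $Z$ and the local system $\ad\rho$. By \cite[Theorem~2.4]{aps2}, if $W$ is a compact oriented 4-manifold with $\partial W=-Z_0\sqcup Z_1$ and $\rho\in R(\pi_1(W))$, then
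\begin{equation} \label{eq:aps}
\eta(Z_1,\rho)-\eta(Z_0,\rho)=3\sign(W)-\sign(W;\ad\rho).
\end{equation}

Any $r\in\Q$ has a continued fraction expansion
\[ r=a_1-\cfrac{1}{a_2-\cfrac{1}{\ddots-\cfrac{1}{a_k}}} \]
with integers $a_i$ such that $a_i\geq2$ for $i\geq2$. Let $K_1=K$, and let $K_2,\dots,K_k$ be a chain of unknots near $K$ in which each $K_{i+1}$ is a meridian of $K_i$. Attaching a 2-handle to $Y\times[0,1]$ along each $K_i$, with framing $a_i$, gives a cobordism $W_r$ from $Y$ to $Y_r(K)$. All of the attaching circles are null-homotopic, so
\begin{equation} \label{eq:wedge}
W_r\simeq Y\vee S_1\vee\dots\vee S_k,
\end{equation}
where the 2-sphere $S_i$ is the core of the $i$th handle capped off by a null-homotopy. In particular $\pi_1(W_r)=\Gamma$, and the inclusion of $Y_r(K)$ induces the map \eqref{eq:quotient}.

The second formula below plays the role that the Ni--Wu formula plays in \cite{bs}. What matters most about both formulas is that their right sides are nonnegative.

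\begin{proposition} \label{prop:formulas}
For all rational $r>0$ and all $\rho\in R(\Gamma)$, we have
\begin{align*}
h(Y_r(K),\rho)-h(Y,\rho)&=\dim\ker(r+L_\rho),\\
\eta(Y_r(K),\rho)-\eta(Y,\rho)&=3-\sign(r+L_\rho).
\end{align*}
\end{proposition}

\begin{proof}
Let $W=W_r$, and let $Q$ be the linking matrix of the framed link $K_1\cup\dots\cup K_k$. The matrix $Q'$ obtained by deleting its first row and column is positive definite, and the Schur complement of $Q'$ in $Q$ is $r$. Thus $\sign(W)=k$.

By \eqref{eq:wedge} we have
\[ H_2(W;\ad\rho)=H_2(Y;\ad\rho)\oplus\su^{\oplus k}. \]
The first summand comes from the boundary, so it lies in the radical of the intersection form. The form on the second summand is obtained by applying $\Ad_\rho$ to the equivariant intersection matrix of the $S_i$. The entries of that matrix are the linking numbers in $\tilde Y$ of the framed lifts of the $K_i$. For $i\geq2$, each lift of $K_i$ bounds a small disk that meets only its neighbors in the same lift of the chain. Lemma~\ref{lem:linking} therefore shows that the matrix is $Q$ with $\ell$ added to its top left entry. Taking the Schur complement again, we find that the form on $\su^{\oplus k}$ is congruent to
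\begin{equation} \label{eq:form}
(r+L_\rho)\oplus(Q'\otimes I_3).
\end{equation}
Hence $\sign(W;\ad\rho)=\sign(r+L_\rho)+3(k-1)$, and the second formula follows from \eqref{eq:aps}.

For the first formula, we use the exact sequence with coefficients in $\ad\rho$
\[ H_2(W)\to H_2(W,Y_r(K))\to H_1(Y_r(K))\to H_1(W)\to0. \]
Here $H_1(W)=H_1(Y)$, and $H_2(W,Y_r(K))\cong\su^{\oplus k}$ is spanned by the cocores of the handles. The first map vanishes on $H_2(Y)$, since $Y\times\{0\}$ misses the cocores, and on $\su^{\oplus k}$ it is given by the intersection form. By \eqref{eq:form}, its cokernel has the same dimension as $\ker(r+L_\rho)$.
\end{proof}

We also need to know how these invariants vary with $\rho$. Both of the following facts are standard.

\begin{lemma} \label{lem:vary}
For each $c$, the set $\{\rho\in R(\Gamma)\mid h(Y,\rho)\geq c\}$ is algebraic. The function $\rho\mapsto\eta(Y,\rho)$ is bounded on $R(\Gamma)$.
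\end{lemma}

\begin{proof}
If we fix a finite cell structure on $Y$, then the twisted boundary maps are matrices of polynomials in $\rho$, and
\[ h(Y,\rho)=\dim C_1-\operatorname{rank}\partial_1-\operatorname{rank}\partial_2. \]
This proves the first claim.

For the second, fix a metric on $Y$. Since $R(\Gamma)$ is compact, every $\rho$ is the holonomy of a flat connection $d+a$ on the trivial $SU(2)$ bundle, with $\|a\|_{C^1}$ bounded independently of $\rho$. Let $D_t$ be the odd signature operator coupled to the adjoint connection of $d+ta$, so that $\eta(Y,\rho)$ is the difference of the eta invariants of $D_1$ and $D_0$. By \cite{aps3}, this difference is a fixed linear combination of a Chern--Simons integral, the spectral flow of the path $D_t$, and the dimensions of $\ker D_0$ and $\ker D_1$. The integral is bounded in terms of $\|a\|_{C^1}$. The operators $D_t-D_0$ are bundle endomorphisms whose norms are at most some $c'$ independent of $\rho$ and $t$. Thus each of the remaining terms is bounded by the number of eigenvalues of $D_0$ in $[-c',c']$.
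\end{proof}

\section{Comparing gradings} \label{sec:gradings}

In this section we prove Theorem~\ref{thm:rigid}. The argument in \cite{bs} sums a one-sided inequality over a finite set of $\mathrm{Spin}^c$ structures. Our set of representations is infinite, so we use two other forms of finiteness. One is that a real algebraic set has finitely many components. The other is the following lemma; the same Noetherian property of representation varieties was exploited by Agol in \cite{agol}.

\begin{lemma} \label{lem:noetherian}
Let $\cR$ be a real algebraic set, and let $\varphi:\cR\to\cR$ be an injection which takes algebraic subsets to algebraic subsets. If $Z\subset\cR$ is algebraic and $\varphi(Z)\subset Z$, then $\varphi(Z)=Z$.
\end{lemma}

\begin{proof}
The descending chain of algebraic sets $Z\supset\varphi(Z)\supset\varphi^2(Z)\supset\cdots$ stabilizes. Thus $\varphi^n(\varphi(Z))=\varphi^n(Z)$ for some $n$, and $\varphi^n$ is injective.
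\end{proof}

Fix $r=\frac pq>0$ with $p\in\{1,2\}$, and set
\[ \cR=R(\Gamma)\times\{\epsilon\in\{\pm1\}\mid\epsilon^p=1\}. \]
Let $n:G\to\Z$ be given by intersection with a Seifert surface, so that $n(\mu)=1$ and $n(\lambda)=0$. We define
\[ \iota_K:\cR\to R(\pi_1(Y_r(K))), \qquad \iota_K(\rho,\epsilon)(g)=\epsilon^{n(g)}\rho(g). \]
Note that $\iota_K(\rho,\epsilon)$ has the same adjoint representation as $\rho$.

\begin{lemma} \label{lem:iota}
The map $\iota_K$ is an isomorphism of real algebraic sets onto
\[ \{\sigma\in R(\pi_1(Y_r(K)))\mid\sigma(\mu)=\pm1\}. \]
When $K$ is the unknot, this is all of $R(\pi_1(Y_r(K)))$.
\end{lemma}

\begin{proof}
If $\sigma(\mu)=\epsilon\in\{\pm1\}$, then $\sigma(\lambda)=1$ by \eqref{eq:central}, and hence $\epsilon^p=1$. The representation $g\mapsto\epsilon^{n(g)}\sigma(g)$ kills $\mu$, so it belongs to $R(\Gamma)$. This defines a polynomial inverse to $\iota_K$. For the unknot we have $\lambda=1$, so every $\sigma$ satisfies $\sigma(\mu)^2=1$, and the only such elements of $SU(2)$ are $\pm1$.
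\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
An orientation-preserving homeomorphism $f:Y_r(U)\to Y_r(K)$ induces an isomorphism $f^*$ of representation varieties, which preserves the invariants $h$ and $\eta$. We define
\[ \varphi=\iota_U^{-1}\circ f^*\circ\iota_K:\cR\to\cR. \]
By Lemma~\ref{lem:iota}, this is an isomorphism onto an algebraic subset of $\cR$. Lemma~\ref{lem:noetherian} with $Z=\cR$ shows that $\varphi$ is onto. Then $\iota_K$ is onto as well, which is the first claim of the theorem. It also follows that $\varphi$ is a homeomorphism.

For $x=(\rho,\epsilon)\in\cR$, we abbreviate $h(x)=h(Y,\rho)$, $\eta(x)=\eta(Y,\rho)$, and $L_x=L_\rho$. The unknot has $\ell=0$, so Proposition~\ref{prop:formulas} gives
\[ h(Y_r(U),\iota_U(x))=h(x), \qquad \eta(Y_r(U),\iota_U(x))=\eta(x). \]
Applying the same proposition to $K$, we obtain
\begin{align}
h(\varphi(x))&=h(x)+\dim\ker(r+L_x), \label{eq:h-shift}\\
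\eta(\varphi(x))&=\eta(x)+\nu(x), \qquad\text{where } \nu(x)=3-\sign(r+L_x)\geq0. \label{eq:eta-shift}
\end{align}
We will show that the shifts in both equations vanish.

Each set $Z_c=\{x\in\cR\mid h(x)\geq c\}$ is algebraic by Lemma~\ref{lem:vary}, and $\varphi(Z_c)\subset Z_c$ by \eqref{eq:h-shift}. Thus $\varphi(Z_c)=Z_c$ for all $c$, by Lemma~\ref{lem:noetherian}. Since $\varphi$ is injective, this means that $h\circ\varphi=h$. Hence $r+L_x$ is invertible for every $x$.

A continuous family of invertible symmetric operators has locally constant signature, so $\nu$ is constant on each component of $\cR$. There are finitely many components and $\varphi$ permutes them. The sequence $\nu(\varphi^j(x))$ is therefore periodic in $j$ for each $x$. On the other hand, \eqref{eq:eta-shift} gives
\[ \sum_{j=0}^{N-1}\nu(\varphi^j(x))=\eta(\varphi^N(x))-\eta(x), \]
which is bounded independently of $N$ by Lemma~\ref{lem:vary}. A periodic, nonnegative sequence with bounded partial sums is identically zero. So $\nu(x)=0$, which says that $r+L_x$ is positive definite.
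\end{proof}

\section{The pillowcase} \label{sec:pillowcase}

In this section $Y$ is a rational homology sphere, and $K\subset Y$ is still null-homotopic. We record the peripheral behavior of the representations of $G$ in the set
\[ P=\left\{(\alpha,\beta)\in[0,\pi]\times\R \;\middle|\; \sigma(\mu)=e^{\bi\alpha}\text{ and }\sigma(\lambda)=e^{\bi\beta}\text{ for some }\sigma\in R(G)\right\}. \]
This is invariant under $\beta\mapsto\beta+2\pi$. Multiplying $\sigma$ by the character $(-1)^{n(g)}$ and conjugating by $\bj$ takes $(\alpha,\beta)$ to $(\pi-\alpha,-\beta)$. Thus $P$ is also invariant under the half-turn
\begin{equation} \label{eq:tau}
\tau(\alpha,\beta)=(\pi-\alpha,-2\pi-\beta).
\end{equation}

\subsection{Framed instanton homology}

Given a closed oriented 3-manifold $Z$ and a 1-cycle $w\subset Z$, the framed instanton homology $I^\#(Z,w)$ is defined from the Floer homology of the $SO(3)$ bundle over $Z\#T^3$ whose second Stiefel--Whitney class is dual to the union of $w$ with a circle factor of $T^3$; see \cite{scaduto}. We use three of its properties.
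\begin{enumerate}
\item We have $I^\#(Z_1\#Z_2,w_1\cup w_2)\cong I^\#(Z_1,w_1)\otimes I^\#(Z_2,w_2)$ \cite[\S7.7]{scaduto}.
\item If $b_1(Z)=0$, then $I^\#(Z,w)$ has Euler characteristic $|H_1(Z;\Z)|$ for every $w$ \cite[Corollary~1.4]{scaduto}, and so it is nonzero.
\item If $Z$ is irreducible with $b_1(Z)=1$, and $w$ has odd intersection with a closed oriented surface in $Z$, then $I^\#(Z,w)\neq0$. Indeed, the unframed instanton homology of this admissible bundle is nonzero by \cite[Theorem~7.21]{km-excision}, and this implies the same for the framed group by \cite[Theorem~1.3]{scaduto}.
\end{enumerate}
We also use the following theorem, which was proved for irreducible rational homology spheres by Hom--Lidman \cite{hl} and in general by Ni.

\begin{theorem}[\cite{ni}] \label{thm:property-r}
Let $K$ be a nontrivial null-homotopic knot in a closed oriented 3-manifold $Y$, such that $Y\setminus K$ has no $S^1\times S^2$ summand. Then $Y_0(K)$ has no $S^1\times S^2$ summand.
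\end{theorem}

Let $K^*\subset Y_0(K)$ denote the core of the surgery torus.

\begin{lemma} \label{lem:nonzero}
If $K$ is nontrivial, then $I^\#(Y_0(K),K^*)\neq0$.
\end{lemma}

\begin{proof}
Since $b_1(Y_0(K))=1$, we can write $Y_0(K)=Z_1\#Z_2$, where $Z_1$ is prime with $b_1(Z_1)=1$ and $Z_2$ is a rational homology sphere. Theorem~\ref{thm:property-r} says that $Z_1\not\cong S^1\times S^2$, so $Z_1$ is irreducible. The curve $K^*$ is homologous to some $w_1\cup w_2$ with $w_i\subset Z_i$. It meets a capped-off Seifert surface once, and $H_2(Y_0(K);\Z)=H_2(Z_1;\Z)$, so $w_1$ has odd intersection with a surface in $Z_1$. The lemma now follows from the three properties above.
\end{proof}

The next proposition is the holonomy perturbation argument of Kronheimer--Mrowka \cite{km-su2}, in the Floer-theoretic form used in \cite{lpz,gsz}.

\begin{proposition} \label{prop:perturb}
Let $b:[0,\pi]\to\R$ be a smooth function which is equal to $-\pi$ near both endpoints. If the graph of $b$ is disjoint from $P$, then $I^\#(Y_0(K),K^*)=0$.
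\end{proposition}

\begin{proof}
The function $b+\pi$ extends to a smooth, odd, $2\pi$-periodic function on $\R$. It is therefore the derivative of an even, $2\pi$-periodic function, which defines a smooth class function on $SU(2)$. This class function determines a holonomy perturbation of the Chern--Simons functional on $Y_0(K)\#T^3$, supported in the surgery torus. Here we form the connected sum away from that torus.

The critical points of such a perturbation were computed by Braam--Donaldson \cite{bd}; see \cite[Lemma~4]{km-su2}. They are flat outside the solid torus. On its boundary, the holonomy angle around the meridian of the solid torus is the derivative of the class function, evaluated at the holonomy angle around the core, up to a universal sign which we absorb into the class function. In our case these two curves are $\lambda$ and $\mu$ respectively, and twisting the bundle along $K^*$ shifts the first angle by $\pi$. A critical point thus restricts on $X$ to some $\sigma\in R(G)$ which, after conjugation, satisfies
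\[ \sigma(\mu)=e^{\bi\alpha}, \qquad \sigma(\lambda)=e^{\bi b(\alpha)} \]
for some $\alpha\in[0,\pi]$. By hypothesis there is no such $\sigma$.

No perturbation supported in the surgery torus has reducible critical points, because the bundle over $T^3$ carries no reducible flat connection. We can therefore use our perturbation to compute $I^\#(Y_0(K),K^*)$, by the invariance of Floer homology under holonomy perturbations \cite[\S\S5.5--5.6]{donaldson}. The resulting chain complex is zero.
\end{proof}

\subsection{An empty sector at the corner}

We now determine the directions from which $P$ can approach the point $(0,0)$.

\begin{lemma} \label{lem:slopes}
Let $(\alpha_n,\beta_n)\in P$ be a sequence converging to $(0,0)$, with all $\alpha_n>0$. Then some subsequence of $\beta_n/\alpha_n$ converges to an eigenvalue of $L_\rho$, for some $\rho\in R(\Gamma)$.
\end{lemma}

\begin{proof}
Choose $\sigma_n\in R(G)$ with $\sigma_n(\mu)=e^{\bi\alpha_n}$ and $\sigma_n(\lambda)=e^{\bi\beta_n}$. Since $R(G)$ is compact, we can pass to a subsequence converging to some $\rho$. Then $\rho(\mu)=1$, so $\rho\in R(\Gamma)$.

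The factors in \eqref{eq:lambda} satisfy
\[ \sigma_n\big(g_j\mu^{\epsilon_j}g_j^{-1}\big)=\cos\alpha_n+\epsilon_j\sin(\alpha_n)\Ad_{\sigma_n(g_j)}\bi. \]
Multiplying these $m$ quaternions gives
\[ e^{\bi\beta_n}=1+\alpha_n\sum_{j=1}^m\epsilon_j\Ad_{\sigma_n(g_j)}\bi+O(\alpha_n^2), \]
where the implied constant depends only on $m$. We take imaginary parts, divide by $\alpha_n$, and let $n\to\infty$ to get
\[ \lim_{n\to\infty}\frac{\sin\beta_n}{\alpha_n}\,\bi=L_\rho(\bi). \]
Thus $\bi$ is an eigenvector of $L_\rho$. Since $\beta_n\to0$, its eigenvalue is $\lim\beta_n/\alpha_n$.
\end{proof}

\begin{lemma} \label{lem:sector}
Let $0<r\leq2$, and suppose that $r+L_\rho$ is positive definite for all $\rho\in R(\Gamma)$. Then there is some $\delta\in(0,\frac\pi2)$ such that $P$ is disjoint from
\[ S_\delta=\left\{(\alpha,\beta)\;\middle|\;0<\alpha\leq\delta,\ \ -2\pi+\tfrac{r\pi}{2}\leq\beta\leq-r\alpha\right\}. \]
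\end{lemma}

\begin{proof}
If not, then we can choose $(\alpha_n,\beta_n)\in P\cap S_{1/n}$ for all $n\geq1$. As $\alpha_n\to0$, equation \eqref{eq:lambda} shows that $e^{\bi\beta_n}\to1$. The $\beta_n$ lie in $[-2\pi+\frac{r\pi}2,0)$, so they converge to $0$. We have $\beta_n/\alpha_n\leq-r$ for all $n$, and so by Lemma~\ref{lem:slopes} some $L_\rho$ has an eigenvalue which is at most $-r$. This contradicts the positivity of $r+L_\rho$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:reps}]
Write $r=\frac pq$. It suffices to show that $P$ contains a point $(\alpha,-r\alpha)$ with $0<\alpha<\pi$. Indeed, the corresponding $\sigma\in R(G)$ satisfies
\[ \sigma(\mu^p\lambda^q)=e^{\bi(p-qr)\alpha}=1, \]
so it descends to $\pi_1(Y_r(K))$, and $\sigma(\mu)\neq\pm1$. Moreover $0<r\alpha<2\pi$, so $\sigma(\lambda)\neq1$. Since $\lambda$ is null-homologous in $X$, this makes $\sigma$ nonabelian and hence irreducible.

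Suppose that $P$ contains no such point. Take $\delta$ as in Lemma~\ref{lem:sector}. Choose a smooth function $\psi:[0,\pi]\to[0,1]$ which vanishes near the endpoints and is equal to $1$ on $[\delta,\pi-\delta]$, and let
\[ b(\alpha)=-\pi+\psi(\alpha)(\pi-r\alpha). \]
Then $b(\alpha)$ always lies between $-\pi$ and $-r\alpha$. We check that $(\alpha,b(\alpha))\notin P$ for each $\alpha$.
\begin{itemize}
\item If $\alpha$ is $0$ or $\pi$, then $b(\alpha)=-\pi$, and the claim follows from \eqref{eq:central}.
\item If $\delta\leq\alpha\leq\pi-\delta$, then $b(\alpha)=-r\alpha$, and the claim holds by assumption.
\item If $0<\alpha\leq\delta$, then $r\leq2$ and $\delta<\frac\pi2$ give
\[ -2\pi+\tfrac{r\pi}2\leq-\pi\leq b(\alpha)\leq-r\alpha. \]
Thus $(\alpha,b(\alpha))\in S_\delta$, and Lemma~\ref{lem:sector} applies.
\item If $\pi-\delta\leq\alpha<\pi$, then we write $(\alpha',\beta')=\tau(\alpha,b(\alpha))$, with $\tau$ as in \eqref{eq:tau}. We have $0<\alpha'\leq\delta$, and $\beta'$ lies between $-\pi$ and $-(2-r)\pi-r\alpha'$. Both of these numbers belong to the interval $[-2\pi+\frac{r\pi}2,-r\alpha']$. Thus $(\alpha',\beta')\in S_\delta$, and the claim follows because $\tau(P)=P$.
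\end{itemize}
Proposition~\ref{prop:perturb} now says that $I^\#(Y_0(K),K^*)=0$. Since $K$ is nontrivial, this contradicts Lemma~\ref{lem:nonzero}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slopes}]
The case $r=0$ follows from Theorem~\ref{thm:property-r}. Otherwise we can assume that $r>0$, since reversing the orientation of $Y$ reverses those of both surgeries and changes the sign of the slope. Then $p\in\{1,2\}$ and $0<r\leq2$.

By Theorem~\ref{thm:rigid}, every $r+L_\rho$ is positive definite, and every $SU(2)$ representation of $\pi_1(Y_r(K))$ sends $\mu$ to $\pm1$. If $K$ were nontrivial, then this would contradict Theorem~\ref{thm:reps}.
\end{proof}

\section{The knot complement problem} \label{sec:complement}

\subsection{Positive first Betti number}

The material in this subsection is not new; it goes back to Gabai \cite{gabai} and Lackenby \cite{lackenby}. We include the short deduction from Gabai's theorem of the statement that we need.

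Let $M$ be a compact oriented 3-manifold whose boundary is a torus. An \emph{$I$-cobordism} from $\partial M$ is a compact, connected submanifold $V\subset M$ with $\partial V=\partial M\sqcup T$, where $T$ is connected and the first homology of each boundary component injects into $H_1(V;\Z)$. The image of $H_1(\partial V;\Q)$ in $H_1(V;\Q)$ has half the dimension of $H_1(\partial V;\Q)$. It follows that $T$ is a torus, and that $H_1(\partial M;\Q)$ and $H_1(T;\Q)$ have the same image.

\begin{theorem}[{\cite[Theorem~1.8]{gabai}}] \label{thm:gabai}
Suppose that $M$ is irreducible, and let $S\subset M$ be a closed surface which is norm-minimizing in a nonzero class in $H_2(M,\partial M)$. If every $I$-cobordism from $\partial M$ in the complement of $S$ is a collar, then for all but at most one slope, the core of the Dehn filling has infinite order in the fundamental group of the filled manifold.
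\end{theorem}

\begin{proposition} \label{prop:b1}
Let $X$ be a compact, oriented, irreducible 3-manifold whose boundary is a torus, with $H_2(X;\Z)\neq0$. Then at most one Dehn filling of $X$ has null-homotopic core.
\end{proposition}

\begin{proof}
Choose a closed, norm-minimizing surface $S\subset X$ in a nonzero homology class. The inner boundary $T$ of any $I$-cobordism $V\subset X\setminus S$ from $\partial X$ is incompressible. It cannot compress into $V$, by the injectivity on homology. If it compressed to the other side, then by irreducibility it would bound a solid torus containing $S$, which is impossible. By Haken finiteness we can therefore take $V$ to be maximal, so that $M=\overline{X\setminus V}$ and $S$ satisfy the hypotheses of Theorem~\ref{thm:gabai}.

The identification of $H_1(\partial X;\Q)$ with $H_1(T;\Q)$ gives a bijection $s\mapsto s'$ between slopes on these tori. For all but at most one $s$, the core $c$ of the filling $M(s')$ has infinite order. Given such an $s$, choose $\theta\in H^1(V;\Z)$ which vanishes on $s$ but not on all of $H_1(\partial X)$. Then $\theta$ extends over the filling $V(s)$, and is nonzero on its core. On $T$, it is $k$ times the intersection number with $s'$, for some $k\neq0$. The quotient map $\pi_1(M)\to\pi_1(M(s'))$ and the map $\gamma\mapsto t^{\theta(\gamma)}$ on $\pi_1(V(s))$ thus combine to give a homomorphism
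\[ \pi_1(X(s))\to\pi_1(M(s'))*_{c=t^k}\langle t\rangle. \]
The infinite cyclic group $\langle t\rangle$ injects into this amalgamated product, and the core of $X(s)$ is sent to a nonzero power of $t$. So this core is not null-homotopic.
\end{proof}

\subsection{Proofs of the main results}

The fundamental group of a closed 3-manifold is residually finite, by geometrization and \cite{hempel}, and is therefore Hopfian. Consequently, if $K$ is null-homotopic and $\pi_1(Y_r(K))\cong\pi_1(Y)$, then the surjection \eqref{eq:quotient} is an isomorphism.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $H_1(Y_{p/q}(K);\Z)\cong H_1(Y;\Z)\oplus\Z/p\Z$, we must have $r=\frac1n$ for some nonzero integer $n$. If $b_1(Y)=0$, then $Y_r(U)\cong Y$ and the result is a case of Theorem~\ref{thm:slopes}.

In general, we write $Y=Y'\#Y''$, where $K\subset Y'$ has irreducible exterior $X'$. The knot $K$ is null-homotopic in $Y'$, because $\pi_1(Y')$ injects into $\pi_1(Y)$. We have $Y'_r(K)\#Y''\cong Y'\#Y''$, so the uniqueness of oriented prime decompositions gives $Y'_r(K)\cong Y'$. If $b_1(Y')=0$, then we are done by the previous paragraph.

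Otherwise $H_2(X';\Z)\neq0$. The map \eqref{eq:quotient} for $K\subset Y'$ is an isomorphism, so $\mu$ and $\lambda$ are both trivial in $\pi_1(Y'_r(K))$. Thus the cores of the two distinct fillings $Y'$ and $Y'_r(K)$ of $X'$ are both null-homotopic. This contradicts Proposition~\ref{prop:b1}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:complement}]
The homeomorphism of exteriors takes the meridian of $K'$ to a slope $r$ on $K$ with $Y_r(K)\cong Y$. If this slope is the meridian of $K$, then the homeomorphism extends over $Y$ and identifies the two knots. If not, then $K$ is the unknot by Theorem~\ref{thm:main}, and $r=\frac1n$. In that case we first compose with a twist along a spanning disk for $K$, which takes $r$ to the meridian, and then extend as before.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:aspherical}]
By \eqref{eq:wedge} there is a retraction $W_r\to Y$. It restricts to a degree one map $f:Y_r(K)\to Y$, which induces \eqref{eq:quotient}. Theorem~\ref{thm:main} says that $f$ is not homotopic to a homeomorphism.

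If $\pi_1(Y_r(K))\cong\pi_1(Y)$, then $f$ is an isomorphism on fundamental groups. By geometrization, $Y_r(K)$ is then aspherical and $f$ is homotopic to a homeomorphism \cite[\S2.1]{afw}, a contradiction. If both manifolds are hyperbolic, then the existence of $f$ implies that $\vol(Y_r(K))\geq\vol(Y)$, with equality only if $f$ is homotopic to an isometry \cite[Theorem~6.4]{thurston}. So the inequality is strict.
\end{proof}

\end{document}
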